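\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\title[Short loops and fibrations]{Short Loops, Fibrations over Tori, and Lower Sectional Curvature Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GH}{\xrightarrow{\mathrm{GH}}}

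\begin{document}

\begin{abstract}
We prove fibration theorems for manifolds that collapse with a lower sectional curvature bound, with no assumption on the limit space. There is $\epsilon(n)>0$ with the following property. If a closed $n$-manifold $M$ has $\sec_M\ge-1$, and every point lies on a loop of length less than $\epsilon(n)$ on which a class $a\in H^1(M;\R)$ has nonzero period, then $a$ is represented by a nowhere vanishing closed $1$-form. In particular $M$ fibers over the circle. No diameter bound is needed, and a version for finite covers gives a virtual fibering theorem in every dimension. We also show that if closed $n$-manifolds $M_i$ with $\sec\ge-1$ converge to an arbitrary compact Alexandrov space $X$, then $M_i$ fibers over a torus of dimension $b_1(M_i)-b_1(X)$ for large $i$. Both results fail under a lower Ricci curvature bound.
\end{abstract}

\maketitle
\tableofcontents

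\section{Introduction}

Suppose that a torus $T^k$ acts on a closed manifold $M$ and that its orbits inject in first homology. Conner and Raymond \cite{CR71} showed that $M$ then fibers over a $k$-torus. A related result in dimension three says that a cohomology class of a graph manifold is fibered if it is nonzero on all Seifert fibers; see \cite{EN85}. Both statements concern manifolds that collapse with bounded curvature, where the theory of Cheeger and Gromov \cite{CG90} provides local torus actions.

Under a lower curvature bound alone no such actions are available. The basic fibration results in this setting are due to Yamaguchi \cite{Y91}. He proved that a manifold collapsing to a \emph{smooth} limit fibers over that limit, and that an almost nonnegatively curved manifold $M$ has a finite cover that fibers over $T^{b_1(M)}$. Huang, Huang, Wang and Zhu recently removed the finite cover and weakened the pinching assumption.

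\begin{theorem}[\cite{HHWZ26}]\label{thm-HHWZ}
Given $n$ and $\kappa$, there is $\delta>0$ such that every closed $n$-manifold with $\diam(M)^2\sec_M\ge-\kappa$ and $\diam(M)^2\Ric_M\ge-\delta$ fibers over $T^{b_1(M)}$.
\end{theorem}

They also treat the fibers of a collapse to a smooth limit. Fibrations of finite covers over nilmanifolds were obtained by Kapovitch, Petrunin and Tuschmann \cite{KPT10} for almost nonnegative sectional curvature, and by Wang \cite{W26} under the assumptions of Theorem \ref{thm-HHWZ}. For a general limit $X$ of $n$-manifolds $M_i$ with a lower Ricci bound and bounded diameter, Zamora \cite{Z22} proved that $b_1(M_i)-b_1(X)\le n-\dim X$. Huang and Wang \cite{HW20} had obtained this inequality for smooth $X$, together with a torus bundle structure in the case of equality.

The fibrations just listed require almost nonnegative curvature or a smooth limit. As Yamaguchi points out in the introduction of \cite{Y12}, a general collapse with a lower sectional curvature bound is expected to carry some fiber structure, but none has been established. We consider the part of that problem which is visible in first homology.

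\begin{prob}\label{prob}
Let $M$ collapse with $\sec_M\ge-1$, and suppose that the collapsed loops are homologically nontrivial. Must $M$ fiber over a torus, however singular the limit is, and even if the diameter is unbounded?
\end{prob}

We answer this affirmatively. Let $\pi:M'\to M$ be a finite covering, possibly the identity, and let $a\in H^1(M';\R)$. The \emph{thin set} $T_\epsilon(a)$ consists of the points $q'\in M'$ for which there is a loop of length less than $\epsilon$ at $\pi(q')$, some power of which lifts to a loop at $q'$ with nonzero $a$-period.

\begin{mainthm}\label{thmA}
For every $n$ there is $\epsilon=\epsilon(n)>0$ with the following property. Let $M$ be a closed $n$-manifold with $\sec_M\ge-1$, and let $M'$ be a finite cover of $M$. Then every $a\in H^1(M';\R)$ is represented by a closed $1$-form that has no zeros on $T_\epsilon(a)$.
\end{mainthm}

The constant is independent of the diameter, the covering and the class. For instance, if $\diam(M)<\epsilon/2$, then \emph{every} nonzero class in $H^1(M;\R)$ has a nowhere vanishing representative. Theorem \ref{thmA} has the following consequence.

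\begin{cor}\label{cor-fiber}
Let $M$ be a closed $n$-manifold with $\sec_M\ge-1$, and suppose that a loop $\gamma_p$ of length less than $\epsilon(n)$ is given at every point $p$.
\begin{enumerate}
\item If every $\gamma_p$ is nonzero in $H_1(M;\Q)$, then $M$ fibers over $S^1$.
\item If every $\gamma_p$ has a power that lifts to a rationally nontrivial $1$-cycle in some finite cover, then a finite cover of $M$ fibers over $S^1$. This is the case if $\pi_1(M)$ is virtually RFRS and every $\gamma_p$ has infinite order in $\pi_1(M)$.
\end{enumerate}
\end{cor}

Here RFRS is the residual condition in Agol's virtual fibering criterion for $3$-manifolds \cite{A08}; we recall it in Section \ref{sec-A}. Infinite order alone is not enough for (2), as the unit tangent bundle of a closed hyperbolic surface shows. It does suffice for the following.

\begin{cor}\label{cor-euler}
Let $M$ be a closed $n$-manifold with $\sec_M\ge-1$. If every point lies on a loop of length less than $\epsilon(n)$ that has infinite order in $\pi_1(M)$, then $\chi(M)=0$.
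\end{cor}

When the diameter is bounded, we obtain one circle factor for each unit of the first Betti number lost in the limit.

\begin{mainthm}\label{thmB}
Let $M_i$ be closed $n$-manifolds with $\sec_{M_i}\ge-1$ that converge to a compact Alexandrov space $X$. For all large $i$, if $k=b_1(M_i)-b_1(X)$ is positive, then $M_i$ is a smooth fiber bundle over $T^k$ with connected fibers.
\end{mainthm}

The space $X$ may have boundary and arbitrary singularities. The dimension $k$ is optimal, as one sees by shrinking the torus factor of $S^2\times T^k$.

\begin{rem}
Anderson \cite{An92} constructed closed manifolds with bounded diameter, $|\Ric|\to0$ and $b_1>0$, no cover of which fibers over $S^1$. After a slow rescaling they converge to a point with $\Ric\ge-1$. Thus neither theorem holds under a lower Ricci bound. Our constants come from compactness arguments and are not effective. We do not know whether Theorem \ref{thmA} extends to $\R^k$-valued classes with $k\ge2$.
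\end{rem}

Theorem \ref{thmA} rests on a structure theorem that does not involve the class $a$. For $x\in M$, fix a lift $\tilde x$ to the universal cover $\tilde M$, and put
\begin{gather*}
S(x,r)=\{\gamma\in\pi_1(M):d(\tilde x,\gamma\tilde x)\le4r\},\qquad \Gamma(x,r)=\langle S(x,r)\rangle,\\
U(x,r)=\Gamma(x,r)\cdot B_{r/2}(\tilde x).
\end{gather*}
Then $U(x,r)/\Gamma(x,r)=B_{r/2}(x)$. Let $r_0(n)$ and $C_0(n)$ be the constants in the Margulis lemma (Theorem \ref{thm-margulis}).

\begin{defn}\label{def-adapted}
A closed ball $Z=\bar B_\rho(x)$ is \emph{adapted} to a smooth function $f:M\to\R$ if there is $r\in[4\rho,r_0]$ for which the following holds. For every subgroup $\Lambda\le\Gamma(x,r)$ of index at most $C_0$ and every nonzero homomorphism $b:\Lambda\to\R$, there is a smooth function $u$ on $U(x,r)$ such that
\begin{enumerate}
\item[(i)] $u\circ\gamma=u+b(\gamma)$ for all $\gamma\in\Lambda$;
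\item[(ii)] $df+t\,du\ne0$ for all $t>0$, at every point of $U(x,r)$ over $Z$.
\end{enumerate}
\end{defn}

\begin{theorem}\label{thm-structure}
For every $n$ there is $c(n)>0$ such that every closed $n$-manifold with $\sec\ge-1$ carries a smooth function $f$ and finitely many disjoint closed balls $\bar B_{\rho_l}(x_l)$ with the following properties. Each ball is adapted to $f$, each $\rho_l\ge c(n)$, and all critical points of $f$ lie in $\bigcup_lB_{\rho_l}(x_l)$.
\end{theorem}

We now describe the proofs. The starting point is the method of \cite{HHWZ26}: pass to a covering space, detect cohomology classes in the limit of the deck groups, build an equivariant map to $\R^k$, use the sectional curvature bound to show that it is nondegenerate, and descend. In \cite{HHWZ26} the limit of the covers splits off a Euclidean factor, and nondegeneracy comes from this splitting. In our setting the limit need not split. We use instead that the orbits of a one-parameter group of isometries of an Alexandrov space are infinitesimally straight. Along such an orbit, the derivative of an equivariant semiconcave function is determined by its periods. This proves Theorem \ref{thmB}.

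Theorem \ref{thmA} needs more, because the periods of $a$ can have unrelated sizes in different places. The local forms then cannot be glued by a partition of unity. We therefore use them only on the disjoint balls of Theorem \ref{thm-structure}, and let a large multiple of $df$ dominate elsewhere. The function $f$ is built from a maximum of Perelman's strictly concave functions \cite{P93,K02,Pet07}, flattened near its finitely many critical points. Coverings by such functions were studied in \cite{MY19,F20}, and Morse theory for functions of minimum type in \cite{GR97}.

Section \ref{sec-prelim} collects background material. Section \ref{sec-orbits} constructs the equivariant functions. Assuming Theorem \ref{thm-structure}, we prove Theorem \ref{thmA} and the corollaries in Section \ref{sec-A}. Theorem \ref{thmB} is proved in Section \ref{sec-B}, and Theorem \ref{thm-structure} in Section \ref{sec-structure}. Appendix \ref{sec-app} provides the strictly concave functions in the form we need.

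\section{Preliminaries}\label{sec-prelim}

Manifolds denoted by $M$ or $M_i$ are closed, connected and $n$-dimensional, with $\sec\ge-1$. We write $|xy|$ for distance and $B_r(K)$ for the open $r$-neighborhood of a set $K$. Geodesics are minimizing. We refer to \cite{BGP92} for Alexandrov spaces; $\Sigma_q$ is the space of directions at $q$.

\subsection{Equivariant convergence and the Margulis lemma}

Let $x_i\in M_i$ and $\Gamma_i=\pi_1(M_i)$. By \cite{FY92}, after passing to a subsequence,
\begin{equation}\label{eq-eGH}
(\tilde M_i,\tilde x_i,\Gamma_i)\GH(\tilde X,\tilde x,G),\qquad (M_i,x_i)\GH(X,x),\qquad X=\tilde X/G.
\end{equation}
Here $\tilde X$ is a finite-dimensional Alexandrov space and $G$ is a closed group of isometries. Thus $G$ acts properly, and it is a Lie group by \cite{FY94}. We write $G_0$ for its identity component and $G_{\tilde x}$ for the compact stabilizer of $\tilde x$. The \emph{displacement} of $g\in G$ is $d(\tilde x,g\tilde x)$.

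The following form of the Margulis lemma is contained in \cite[Theorem 1]{KW11}; see also \cite{KPT10}.

\begin{theorem}\label{thm-margulis}
There are $r_0(n)>0$ and $C_0(n)$ such that, for $r\le r_0$, the group $\Gamma(x,r)$ has a normal nilpotent subgroup of index at most $C_0$.
\end{theorem}

\subsection{Lifts of semiconcave functions}

A function $g$ is \emph{$\lambda$-concave} if $g(\gamma(t))-\lambda t^2/2$ is concave along every unit speed geodesic $\gamma$ in its domain. On a Riemannian manifold, a Lipschitz $\lambda$-concave function can be uniformly approximated on compact sets by smooth functions, with an arbitrarily small increase of $\lambda$ and of the Lipschitz constant \cite{GW79}. The approximation is given by Riemannian convolution, so it commutes with isometries and with the addition of constants.

Suppose that $(M_i,x_i)\GH(X,x)$, and let $g$ be a function on a ball in $X$. A \emph{lift} of $g$ is a sequence of smooth functions $g_i$ on the corresponding balls that converges to $g$ and satisfies
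\[
|\nabla g_i|\le L,\qquad\Hess g_i\le L
\]
for some $L$ independent of $i$. In this case $g$ is $L$-concave. By smoothing, a minimum of finitely many functions with lifts has a lift on any smaller ball. We use the same terms for the convergence $\tilde M_i\to\tilde X$.

\begin{lem}\label{lem-derivative}
Let $g_i$ be a lift of $g$, and let $q_i\to q$ and $z_i\to z\ne q$. Let $\xi_i$ be the initial unit vector of a geodesic from $q_i$ to $z_i$ in the domain of $g_i$. Then
\[
\liminf_{i\to\infty}dg_i(\xi_i)\ge\frac{g(z)-g(q)}{|qz|}-\frac L2|qz|.
\]
If $g$ is concave, the last term can be omitted.
\end{lem}

\begin{proof}
The inequality is Taylor's formula along the geodesic. For the second statement, pass to a subsequence along which the geodesics converge to a geodesic $\gamma$. Apply the inequality with $\gamma(t)$ in place of $z$, use the concavity of $g\circ\gamma$, and let $t\to0$.
\end{proof}

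The next lemma is a variant of Perelman's construction and is proved in Appendix \ref{sec-app}.

\begin{lem}\label{lem-cap}
Let $(M_i,x_i)\GH(X,x)$ and $\lambda,\tau>0$. For every small $r>0$ there is a $(-\lambda)$-concave function $\varphi$ on $B_{3r}(x)$ such that $\varphi(x)>0$ and $\varphi<0$ outside $B_{r/2}(x)$. It has a lift with $|\nabla\varphi_i|\le\tau$.
\end{lem}

\subsection{The regularized maximum}

Fix a smooth convex function $\beta$ that vanishes exactly on $(-\infty,-1]$ and has $\beta(0)=1$. For $e>0$, let $\max_e(t_1,\dots,t_N)$ be the unique number $y$ with
\[
\sum_\alpha\beta\bigl((t_\alpha-y)/e\bigr)=1.
\]
This is a smooth function that commutes with adding a constant to all arguments. Its partial derivatives are nonnegative and sum to $1$, and its second derivatives are bounded in terms of $e$ and $N$. An argument that is at most $\max_\alpha t_\alpha-e$ has zero partial derivative and can be deleted without changing the value. Finally, $\max_e(t)=t$ when $N=1$.

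\section{Orbits of the limit group and equivariant functions}\label{sec-orbits}

Throughout this section we consider a convergence \eqref{eq-eGH}.

\begin{lem}\label{lem-speed}
Let $h_t$ be a one-parameter subgroup of $G$ that does not fix $q\in\tilde X$. Then $v=\lim_{t\downarrow0}d(q,h_tq)/t$ exists and lies in $(0,\infty)$.
\end{lem}

\begin{proof}
The function $t\mapsto d(q,h_tq)$ is continuous and subadditive. Hence the limit exists and equals $\sup_{t>0}d(q,h_tq)/t>0$. We show that it is finite.

Choose a finite set $P$ of interior points of geodesics issuing from $q$, whose directions are $\pi/8$-dense in $\Sigma_q$. The geodesic from $q$ to each $p\in P$ is unique. So for some small $s_0>0$ and all $|s|\le s_0$, every geodesic from $q$ to $h_sp$ starts within angle $\pi/8$ of it. Let $\zeta\ge0$ be smooth, with support in $[-s_0,s_0]$ and integral $1$, and set
\[
D_p(z)=\int\zeta(s)\,d(h_sp,z)\,ds.
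\]
Given $z$ close to $q$, choose $p\in P$ whose direction is within $\pi/8$ of a direction to $z$. Hinge comparison gives $D_p(z)\le D_p(q)-|qz|/2$. On the other hand,
\[
D_p(h_tq)=\int\zeta(s+t)\,d(h_sp,q)\,ds
\]
is a smooth function of $t$. Therefore $d(q,h_tq)\le2\max_{p\in P}|D_p(h_tq)-D_p(q)|\le Ct$ for small $t$.
\end{proof}

\begin{lem}\label{lem-vertical}
Let $h_t$, $q$ and $v$ be as in Lemma \ref{lem-speed}, and let $\tilde M_i\ni q_i\to q$. Let $g^1,\dots,g^N$ be functions near $q$ with lifts $g^j_i$, and suppose that $g^j(h_tq)=g^j(q)+s_jt$ for small $|t|$. Then there are unit vectors $V_i$ at $q_i$ with $dg_i^j(V_i)\to s_j/v$ for every $j$.
\end{lem}

\begin{proof}
Fix a small $t>0$. Let $V_i^\pm$ be directions from $q_i$ to points converging to $h_{\pm t}q$. Since $d(h_{-t}q,h_tq)=d(q,h_{2t}q)$, Lemma \ref{lem-speed} shows that the comparison angle at $q$ between $h_{-t}q$ and $h_tq$ tends to $\pi$ as $t\to0$. Toponogov's theorem and Lemma \ref{lem-derivative} give
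\[
\limsup_{i\to\infty}|V_i^++V_i^-|\le\omega(t),\qquad \liminf_{i\to\infty}dg_i^j(V_i^\pm)\ge\pm\frac{s_j}v-\omega(t),
\]
where $\omega(t)\to0$ as $t\to0$. The gradients are bounded, so these inequalities bound $dg_i^j(V_i^+)$ from both sides. Take $V_i=V_i^+$, with $t=t_i$ tending to $0$ slowly.
\end{proof}

Now fix $r>0$ and an open subgroup $G'\le G$ such that
\begin{equation}\label{eq-G'}
\begin{gathered}
\text{$G'$ contains every element of displacement at most $4r$, and}\\
\text{$G'$ is generated by elements of displacement less than $r$.}
\end{gathered}
\end{equation}
Write $\|\gamma\|$ for word length in $\Gamma(x_i,r)$ with respect to $S(x_i,r)$. A sequence of bounded word length subconverges to an element of $G'$. Conversely, suppose that $\Gamma_i\ni\gamma_i\to g\in G'$. Write $g$ as a product of elements of displacement less than $r$, and approximate each factor. The remaining error tends to the identity. Hence $\gamma_i\in\Gamma(x_i,r)$ for large $i$, and $\|\gamma_i\|$ is bounded.

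\begin{prop}\label{prop-potential}
Assume \eqref{eq-G'}. Let $\Lambda_i\le\Gamma(x_i,r)$ have index at most $C$, and let $b_i:\Lambda_i\to\R^k$ be homomorphisms with $|b_i(\gamma)|\le C\|\gamma\|$. After passing to a subsequence, the following hold.
\begin{enumerate}
\item The elements of $G'$ that are limits of elements of $\Lambda_i$ form a subgroup $\Lambda$ containing $G_0$. There is a continuous homomorphism $b:\Lambda\to\R^k$ such that $b_i(\gamma_i)\to b(g)$ whenever $\Lambda_i\ni\gamma_i\to g\in\Lambda$.
\item There are smooth maps $u_i:U(x_i,r)\to\R^k$, with uniformly bounded differentials, such that $u_i\circ\gamma=u_i+b_i(\gamma)$ for all $\gamma\in\Lambda_i$.
\item Let $0\ne w\in b(G_0)$. Let $\tilde q_i\in\Gamma(x_i,r)\cdot\bar B_{r/3}(\tilde x_i)$ converge to a point $\tilde q$ over $q\in X$. Let $g_i^1,\dots,g_i^N$ be lifts to $M_i$ of functions defined near $q$. Then, along a subsequence, there are unit vectors $V_i$ at $\tilde q_i$ and a number $s>0$ with
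\[
du_i(V_i)\to sw,\qquad dg_i^j(V_i)\to0\quad(1\le j\le N).
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) Pass to a subsequence along which $\Lambda_i$ converges. Choose representatives of word length at most $C$ for the right cosets of $\Lambda_i$, with the identity representing $\Lambda_i$. Their limits show that $\Lambda$ is a closed subgroup of finite index in $G'$. It is therefore open and contains $G_0$.

If $\Lambda_i\ni\gamma_i\to g\in G'$, then $b_i(\gamma_i)$ is bounded. If $g=1$, there are $N_i\to\infty$ with $\gamma_i^{N_i}\in S(x_i,r)$, so $|b_i(\gamma_i)|\le C/N_i\to0$. Thus the $b_i$ are asymptotically equicontinuous, and the Arzel\`a--Ascoli argument gives $b$.

(2) We work with one component at a time. Extend $b_i$ to $\Gamma(x_i,r)$ by $b_i(\lambda s)=b_i(\lambda)$, where $\lambda\in\Lambda_i$ and $s$ is one of the chosen representatives. Then $b_i(\lambda\gamma)=b_i(\lambda)+b_i(\gamma)$ for $\lambda\in\Lambda_i$, and
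\[
|b_i(\gamma)-b_i(\gamma')|\le C_1:=C(2C+1)\qquad\text{if }\gamma^{-1}\gamma'\in S(x_i,r).
\]
For $z\in\Gamma(x_i,r)\cdot B_r(\tilde x_i)$, define
\[
u_i^0(z)=\min\bigl\{b_i(\gamma)+C_1r^{-2}d(z,\gamma\tilde x_i)^2:\ \gamma\in\Gamma(x_i,r),\ d(z,\gamma\tilde x_i)\le3r\bigr\}.
\]
Choose $\gamma_0$ with $d(z,\gamma_0\tilde x_i)<r$. Its term is less than $b_i(\gamma_0)+C_1$. A term with $d(z,\gamma\tilde x_i)\ge2r$ is at least $b_i(\gamma_0)+3C_1$. Hence the constraint is inactive, and $u_i^0$ is locally a minimum of finitely many functions with uniform Lipschitz and concavity constants. It is also equivariant. Smoothing gives $u_i$ on $U(x_i,r)$, each component of which has a uniformly bounded gradient and a uniform upper Hessian bound.

(3) Since $b(G_0)$ is the image of the differential of $b$, there is a one-parameter subgroup $h_t$ with $b(h_t)=tw$. Along a subsequence, $u_i-u_i(\tilde q_i)$ converges near $\tilde q$ to a map $u$. By (1) and (2), $u(h_t\tilde q)=tw$ for small $|t|$. In particular $h_t$ does not fix $\tilde q$. The pullbacks of the $g_i^j$ converge to functions that are constant along the orbit. Apply Lemma \ref{lem-vertical} to these functions and to the components of $u$, and put $s=1/v$.
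\end{proof}

\section{Proof of the fibering Theorem \ref{thmA}}\label{sec-A}

In this section we assume Theorem \ref{thm-structure} and set $\epsilon(n)=c(n)$. Let $f$ and $Z_l=\bar B_{\rho_l}(x_l)$ be given by that theorem, and let $r_l$ be the corresponding radii in Definition \ref{def-adapted}.

\begin{lem}\label{lem-extend}
Let $\Gamma$ be finitely generated, with a normal nilpotent subgroup $N$ of finite index. Let $\Gamma'\le\Gamma$ have finite index. Then every homomorphism $a:\Gamma'\to\R$ extends to $N\Gamma'$.
\end{lem}

\begin{proof}
The nilpotent groups $N$ and $N\cap\Gamma'$ have the same Malcev completion. Hence $a|_{N\cap\Gamma'}$ has a unique extension $\hat a$ to $N$. By uniqueness, $\hat a$ is invariant under conjugation by $\Gamma'$. So $\nu\gamma\mapsto\hat a(\nu)+a(\gamma)$, for $\nu\in N$ and $\gamma\in\Gamma'$, is a well-defined homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
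The preimage of $B_{r_l/2}(x_l)$ in $M'$ is a finite disjoint union of open sets of the form
\[
W=U(x_l,r_l)/\Gamma_W,\qquad\Gamma_W=\Gamma(x_l,r_l)\cap\pi_1(M',x'),
\]
where $x'$ is any point of $W$ over $x_l$. Let $Z_W$ be the part of $W$ over $Z_l$. As $l$ and $W$ vary, the sets $Z_W$ are compact and pairwise disjoint. Call $W$ \emph{essential} if $a$ is nonzero on $\Gamma_W$.

Suppose that $q'\in T_\epsilon(a)\cap Z_W$. Conjugate the short loop at $\pi(q')$ by a geodesic to $x_l$. The result has length less than $2\rho_l+\epsilon\le4r_l$, so it lies in $\Gamma(x_l,r_l)$. One of its powers lies in $\Gamma_W$ and has nonzero period. Thus $W$ is essential whenever $Z_W$ meets $T_\epsilon(a)$.

Let $W$ be essential. By Theorem \ref{thm-margulis} and Lemma \ref{lem-extend}, $a|_{\Gamma_W}$ extends to a subgroup of $\Gamma(x_l,r_l)$ of index at most $C_0$. Definition \ref{def-adapted} then gives a closed form $\theta_W$ on $W$ that represents $a|_W$ and satisfies
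\begin{equation}\label{eq-nonzero}
df+t\theta_W\ne0\quad\text{on }Z_W\text{ for all }t>0.
\end{equation}
Here $f$ also denotes its pullback to $M'$.

Take any closed form representing $a$ on $M'$. On $W$ it differs from $\theta_W$ by an exact form. Cutting off the primitives in disjoint neighborhoods of the sets $Z_W$, we obtain a representative $\theta$ of $a$ that equals $\theta_W$ near $Z_W$ for every essential $W$.

The form $df$ is bounded away from zero outside the union of all the $Z_W$. So $\theta+t^{-1}df$ has no zeros there when $t>0$ is small. By \eqref{eq-nonzero}, it has no zeros on $Z_W$ for essential $W$ either. It therefore represents $a$ and has no zeros on $T_\epsilon(a)$.
\end{proof}

We use Tischler's observation \cite{T70} that a closed manifold with $k$ pointwise independent closed $1$-forms fibers over $T^k$. Indeed, a small perturbation makes their classes rational, and integer multiples of the new forms define a submersion to $T^k$.

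\begin{proof}[Proof of Corollary \ref{cor-fiber}]
For (1), choose $a\in H^1(M;\R)$ that is injective on $H_1(M;\Z)$ modulo torsion. Then $T_\epsilon(a)=M$, and Theorem \ref{thmA} applies.

For (2), note that the loops $\gamma_p$ represent only finitely many conjugacy classes. Choose a cover as in the assumption for each class, and let $M'$ be a finite normal cover of $M$ that dominates them all. For each $p$, some power of $\gamma_p$ lifts to a rationally nontrivial cycle in $M'$. By normality this holds at every point over $p$. Choose $a$ injective on $H_1(M';\Z)$ modulo torsion. Then $T_\epsilon(a)=M'$.

A group is RFRS if it has a chain $\Delta_0\supset\Delta_1\supset\cdots$ of normal subgroups of finite index, starting with the whole group and with trivial intersection, such that $\Delta_{j+1}$ contains the kernel of $\Delta_j\to H_1(\Delta_j;\Q)$. Suppose that $\Delta_0$ has finite index in $\pi_1(M)$. An element of infinite order has a nontrivial power in $\Delta_0$. This power lies in $\Delta_j\setminus\Delta_{j+1}$ for some $j$, so it is nonzero in $H_1(\Delta_j;\Q)$.
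\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-euler}]
Each group $\Gamma(x_l,r_l)$ is infinite. Its nilpotent subgroup $N$ from Theorem \ref{thm-margulis} is infinite and finitely generated, so it has a nonzero homomorphism to $\R$. Let $u$ be the corresponding function in Definition \ref{def-adapted}. Consider the preimage of $Z_l$ in the finite cover $U(x_l,r_l)/N$. For small $t>0$, the forms $df+t\,du$ deform $df$ to a form without zeros on this set, and no zero reaches its boundary. The total index of $df$ on this set is therefore zero. Since the index is multiplicative in finite covers, the total index on $Z_l$ is zero too. The Poincar\'e--Hopf theorem gives $\chi(M)=0$.
\end{proof}

\section{Proof of the torus fibration Theorem \ref{thmB}}\label{sec-B}

Suppose that the conclusion fails along a subsequence. Choose $D>0$ with $\diam(M_i)\le D$. By \cite{G81} the numbers $b_1(M_i)$ are bounded, so we may assume that $b_1(M_i)=m$ for all $i$ and that \eqref{eq-eGH} holds. Put $r=3D$. Then $\Gamma(x_i,r)=\Gamma_i$ and $U(x_i,r)=\tilde M_i$, and \eqref{eq-G'} holds with $G'=G$.

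Give the $m$-dimensional space $\Hom(\Gamma_i,\R)$ the norm $\|a\|=\max_{S(x_i,r)}|a|$. By Auerbach's lemma, it has a basis of unit vectors $b_i^1,\dots,b_i^m$ such that
\begin{equation}\label{eq-auerbach}
\Bigl\|\sum_jc_jb_i^j\Bigr\|\ge\max_j|c_j|\qquad\text{for all }(c_1,\dots,c_m)\in\R^m.
\end{equation}
Apply Proposition \ref{prop-potential} with $\Lambda_i=\Gamma_i$ and $b_i=(b_i^1,\dots,b_i^m)$. We obtain $b:G\to\R^m$ and $u_i:\tilde M_i\to\R^m$. By \eqref{eq-auerbach}, no nonzero linear functional vanishes on $b(G)$. Let $E$ be the linear subspace $b(G_0)$.

The following count is the one used in \cite{Z22} and \cite[Section 6]{HHWZ26}.

\begin{claim}
$\dim E\ge m-b_1(X)$.
\end{claim}

\begin{proof}
Let $G''$ be the kernel of the induced map $G\to\R^m/E$. It is an open normal subgroup, and it contains all stabilizers because these are compact. Hence the discrete group $G/G''$ acts freely and properly on the connected space $\tilde X/G''$, with quotient $X$. It follows that $G/G''$ is a quotient of $\pi_1(X)$. Its image spans $\R^m/E$, so $m-\dim E\le b_1(X)$.
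\end{proof}

Let $k=m-b_1(X)$, and choose a $k$-dimensional subspace $E'\subset E$. We claim that, for large $i$, the form $\langle w,du_i\rangle$ has no zeros for any unit vector $w\in E'$. Otherwise, along a subsequence, there are unit vectors $w_i\to w$ in $E'$ and points $\tilde q_i$ at which $\langle w_i,du_i\rangle=0$. By equivariance we may assume that $\tilde q_i\in\bar B_D(\tilde x_i)$ and that these points converge. Proposition \ref{prop-potential}(3) gives vectors $V_i$ with $\langle w_i,du_i(V_i)\rangle\to s>0$, a contradiction.

Thus $M_i$ carries $k$ pointwise independent closed $1$-forms, and so it fibers over $T^k$. The image of $\pi_1(M_i)$ has finite index in $\pi_1(T^k)$. Lifting the fibration to the corresponding covering torus makes the fibers connected. This contradicts the choice of the subsequence and proves Theorem \ref{thmB}. \qed

\section{Adapted functions via strictly concave maxima}\label{sec-structure}

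\subsection{The local construction}

We produce two functions. The first, $H$, has uniform bounds and can be modified again. The second, $\tilde H$, agrees with $H$ outside a few small balls, and these balls are adapted to it.

\begin{prop}\label{prop-local}
Given $n$, $L>0$ and $\tau\in(0,1)$, there are $L'>0$ and $c\in(0,1)$ for which the following holds. Let $F:M\to\R$ be smooth, with $|\nabla F|\le L$ and $\Hess F\le L$. Let $K\subset M$ be nonempty and compact, with $\diam(K)\le2$. Then there are smooth functions $H,\tilde H$ on $M$ and finitely many disjoint closed balls of radius at least $c$ with the following properties. Write $Z$ for the union of these balls and $Z^\circ$ for the union of the corresponding open balls.
\begin{enumerate}
\item $Z\subset B_\tau(K)$, and $H=F$ outside $B_\tau(K)$.
\item $|\nabla(H-F)|\le\tau$ and $\Hess H\le L'$.
\item $|\nabla H|\ge c$ on $B_c(K\cup Z)\setminus Z^\circ$.
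\item $\tilde H=H$ outside a compact subset of $Z^\circ$, and each ball is adapted to $\tilde H$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to show that every sequence $(M_i,F_i,K_i)$ has a subsequence along which the conclusion holds with fixed constants. Choose base points in $K_i$, and subtract constants so that $F_i$ vanishes there. We may assume that $M_i\to X$ in the pointed sense, that $K_i\to K$, and that $F_i\to F$.

\textbf{Step 1. A function with finitely many critical points.}
Apply Lemma \ref{lem-cap} with $\lambda=L+1$ at each point of $K$, using radii less than $\tau/4$. By compactness we obtain finitely many functions $\varphi_\alpha$ on balls $B_{3r_\alpha}(z_\alpha)$ such that at each point of $K$ one of them is positive. The functions $g_\alpha=F+\varphi_\alpha$ are $(-1)$-concave, with lifts $g_{\alpha,i}=F_i+\varphi_{\alpha,i}$. Set
\[
h=\max\bigl(F,\ \max_\alpha g_\alpha\bigr),
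\]
where $g_\alpha$ is omitted outside $B_{r_\alpha}(z_\alpha)$. Choose $s\in(0,\tau)$ so that $h>F$ on the closed $s$-neighborhood $K'$ of $K$.

For $q\in K'$ let $\sigma(q)=\{\alpha:g_\alpha(q)=h(q)\}$. Then $q\in B_{r_\alpha/2}(z_\alpha)$ for all $\alpha\in\sigma(q)$. Call $q$ \emph{critical} if it is a local maximum of $\min_{\alpha\in\sigma(q)}g_\alpha$. Two distinct critical points cannot have the same set $\sigma$, since this minimum is strictly concave along a geodesic joining them. So the set $\mathcal C$ of critical points is finite. After decreasing $s$, we may assume that $\mathcal C\subset K$. By definition, for $q\in K'\setminus\mathcal C$,
\begin{equation}\label{eq-regular}
\text{there is $z$ arbitrarily near $q$ with $g_\alpha(z)>g_\alpha(q)$ for all $\alpha\in\sigma(q)$.}
\end{equation}

\textbf{Step 2. Flattening at a critical point.}
Fix $x\in\mathcal C$ and points $x_i\to x$. Pass to a subsequence for which \eqref{eq-eGH} holds, and let $G'=G_0G_{\tilde x}$. This is an open subgroup of $G$ with finitely many components. Since the action is proper, $G'$ contains all elements of sufficiently small displacement. It is also generated by elements of arbitrarily small displacement. Fix $r\le r_0$ for which \eqref{eq-G'} holds.

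Choose $\rho\le r/4$ so small that the ball $\bar B_{3\rho}(x)$ lies in $B_{s/2}(K)$ and in $B_{r_\alpha}(z_\alpha)$ for all $\alpha\in\sigma(x)$. We also require these balls to be disjoint for distinct points of $\mathcal C$. On $B_{3\rho}(x)$ consider the $(-1)$-concave function
\[
\mu=\min_{\alpha\in\sigma(x)}g_\alpha-h(x).
\]
It has a lift $\mu_i$ on $B_{2\rho}(x_i)$. Since $x$ is critical, $\mu(x)=0$ and $\mu(q)\le-|xq|^2/2$. Let $L_1>0$ be a Lipschitz constant for $\mu$, and set
\[
\eta=\frac{\rho^2}{10},\qquad\delta=\min\Bigl(\frac\eta2,\frac{\eta^2}{100L_1^2}\Bigr).
\]
Choose a smooth nondecreasing function $\psi$ with $\psi(t)=t$ for $t\le0$ and $\psi(t)=\delta$ for $t\ge\delta$. Define
\[
\kappa=h(x)+\psi(2\mu+\eta).
\]
Then $\kappa(x)>h(x)$. Where $|xq|\ge\rho/2$ we have $\mu\le-\rho^2/8$, and therefore
\begin{equation}\label{eq-margin}
\kappa=h(x)+2\mu+\eta\le h(x)+\mu-\frac{\rho^2}{40}\le h-\frac{\rho^2}{40}.
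\end{equation}

For $q\in\bar B_\rho(x)$, define a family $\mathcal A(q)$ of concave functions as follows. It contains each $g_\alpha$ with $g_\alpha(q)=\max(h(q),\kappa(q))$. It also contains $\mu$ if $\kappa(q)\ge h(q)$ and $2\mu(q)+\eta\le\delta$.

\begin{claim}\label{claim-increase}
If $\mathcal A(q)\ne\emptyset$, there is a point $z$ such that $g(z)>g(q)$ for all $g\in\mathcal A(q)$. It can be chosen with $|qz|\le\rho/2$.
\end{claim}

Suppose first that $\mu\notin\mathcal A(q)$. Then $h(q)\ge\kappa(q)$, so $q\ne x$, and \eqref{eq-regular} applies. Now suppose that $\mu\in\mathcal A(q)$. Then $\mu(q)\le-\eta/4$, so $|xq|\ge\eta/(4L_1)$. Let $z$ be a midpoint of $q$ and $x$. Concavity gives $\mu(z)>\mu(q)$. We may assume that $\rho$ was chosen so small that $\sigma(q)\subset\sigma(x)$ on $\bar B_\rho(x)$. Each $g_\alpha\in\mathcal A(q)$ then satisfies $g_\alpha(x)=h(x)$ and $g_\alpha(q)=\kappa(q)\le h(x)+\delta$. Hence
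\[
g_\alpha(z)\ge\frac{g_\alpha(q)+g_\alpha(x)}2+\frac{|xq|^2}8\ge g_\alpha(q)-\frac\delta2+\frac{\eta^2}{128L_1^2}>g_\alpha(q).
\]
This proves the claim.

\textbf{Step 3. The functions on $M_i$.}
Carry out Step 2 at every $x\in\mathcal C$. For $e>0$ define
\[
H_i={\max}_e\bigl(F_i,(g_{\alpha,i})_\alpha\bigr)=F_i+{\max}_e\bigl(0,(\varphi_{\alpha,i})_\alpha\bigr),
\]
again omitting each $g_{\alpha,i}$ outside the ball corresponding to $B_{r_\alpha}(z_\alpha)$. On each $B_{2\rho}(x_i)$ define
\[
\tilde H_i={\max}_e\bigl(F_i,(g_{\alpha,i})_\alpha,\kappa_i\bigr),\qquad\kappa_i=h(x)+\psi(2\mu_i+\eta),
\]
and set $\tilde H_i=H_i$ elsewhere. The balls in the statement are the $\bar B_\rho(x_i)$, one for each $x\in\mathcal C$.

For small $e$ and large $i$, the function $H_i$ is smooth. By \eqref{eq-margin}, so is $\tilde H_i$, and it agrees with $H_i$ outside the balls $\bar B_{3\rho/4}(x_i)$. Properties (1) and (2) hold, with $L'$ depending on $e$ but not on $i$. It remains to find $e$ and $c$ such that (3) and the adaptedness in (4) hold for all large $i$. We show that each holds for all sufficiently small $e$ and all sufficiently large $i$.

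\textbf{Step 4. The gradient bound.}
We claim that $|\nabla H_i|$ has a uniform positive lower bound on $B_{3s/4}(K_i)$ outside the balls $B_\rho(x_i)$. This implies (3). If the claim fails, then along a subsequence there are parameters $e_i\to0$ and points $q_i\to q\in K'\setminus\mathcal C$ with $|\nabla H_i|(q_i)\to0$. For large $i$, the differential $dH_i$ at $q_i$ is a convex combination of the $dg_{\alpha,i}$ with $\alpha\in\sigma(q)$. By \eqref{eq-regular} and Lemma \ref{lem-derivative}, there are unit vectors $\xi_i$ at $q_i$ with $\liminf dg_{\alpha,i}(\xi_i)>0$ for all these $\alpha$. This is a contradiction.

\textbf{Step 5. The balls are adapted.}
Suppose that for some $x\in\mathcal C$ this fails along a subsequence, with parameters $e_i\to0$. Then there are subgroups $\Lambda_i\le\Gamma(x_i,r)$ of index at most $C_0$, and nonzero homomorphisms $b_i:\Lambda_i\to\R$, for which no function $u$ as in Definition \ref{def-adapted} exists.

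By Schreier rewriting, every $\gamma\in\Lambda_i$ is a product of at most $\|\gamma\|$ elements of $\Lambda_i$ of word length at most $2C_0+1$. Multiplying $b_i$ by a positive constant does not affect Definition \ref{def-adapted}. So we may assume that the maximum of $|b_i|$ on these elements is $1$. Then $|b_i(\gamma)|\le\|\gamma\|$, and Proposition \ref{prop-potential} gives $b:\Lambda\to\R$ and functions $u_i$. The elements at which the maxima are attained subconverge in $G'$, so $b\ne0$. Since $G_0$ has finite index in $\Lambda$, it follows that $b(G_0)=\R$.

By assumption, there are $t_i>0$ and points $\tilde q_i\in U(x_i,r)$ over $\bar B_\rho(x_i)$ at which
\begin{equation}\label{eq-zero}
d\tilde H_i+t_i\,du_i=0.
\end{equation}
The cosets of $\Lambda_i$ have representatives of bounded word length. After translating by $\Lambda_i$, we may therefore assume that $\tilde q_i$ converges to a point over some $q\in\bar B_\rho(x)$.

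Since $e_i\to0$ and $\psi'\ge0$, for large $i$ the differential $d\tilde H_i$ at $\tilde q_i$ is a combination, with nonnegative coefficients, of the $dg_i$ for $g\in\mathcal A(q)$. It is zero if $\mathcal A(q)$ is empty. Proposition \ref{prop-potential}(3), with $w=1$, gives unit vectors $V_i$ at $\tilde q_i$ such that
\[
\lim du_i(V_i)>0,\qquad dg_i(V_i)\to0\quad\text{for all }g\in\mathcal A(q).
\]
Claim \ref{claim-increase} and Lemma \ref{lem-derivative} give unit vectors $\xi_i$ at $\tilde q_i$ such that
\[
\liminf dg_i(\xi_i)>0\quad\text{for all }g\in\mathcal A(q).
\]
The forms $du_i$ are uniformly bounded. Hence, for a small fixed $\nu>0$ and all large $i$,
\[
du_i(V_i+\nu\xi_i)>0,\qquad d\tilde H_i(V_i+\nu\xi_i)\ge0.
\]
This contradicts \eqref{eq-zero} and completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm-structure}}

Choose a maximal $1$-separated subset of $M$. By volume comparison, its points can be colored with $J=J(n)$ colors so that points of the same color are at distance at least $10$.

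For $j=0,\dots,J$ we construct smooth functions $H_j,\tilde H_j$, an open set $A_j$, and a finite disjoint union $Z_j$ of closed balls. There will be constants $L_j$ and $c_j\in(0,1]$, depending only on $n$ and $j$, such that:
\begin{enumerate}
\item[(a)] $|\nabla H_j|\le L_j$ and $\Hess H_j\le L_j$;
\item[(b)] $A_j$ contains $B_{c_j}(Z_j)$, and contains $\bar B_1(p)$ for every $p$ of color at most $j$;
\item[(c)] $|\nabla H_j|\ge c_j$ on $A_j\setminus Z_j^\circ$;
\item[(d)] $\tilde H_j=H_j$ outside a compact subset of $Z_j^\circ$, and the balls of $Z_j$ have radius at least $c_j$ and are adapted to $\tilde H_j$.
\end{enumerate}
Start with $H_0=\tilde H_0=0$, $A_0=Z_0=\emptyset$ and $L_0=c_0=1$.

Suppose that stage $j$ is complete. For each point $p$ of color $j+1$, let $K_p=\bar B_1(p)\setminus A_j$. If this set is nonempty, apply Proposition \ref{prop-local} to $H_j$ and $K_p$, with $L=L_j$ and $\tau=c_j/2$. Let $L'$ and $c$ be the resulting constants, and let $Z_p$ be the resulting union of balls.

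The sets $B_\tau(K_p)$ are far apart from each other. By (b), they are at distance at least $c_j/2$ from $Z_j$. We can therefore make all the modifications at once, and they do not affect a neighborhood of $Z_j$. This defines $H_{j+1}$. Define $\tilde H_{j+1}$ to be $\tilde H_j$ on $Z_j$, the new function $\tilde H$ on each $Z_p$, and $H_{j+1}$ elsewhere. Put
\[
Z_{j+1}=Z_j\cup\bigcup_pZ_p,\qquad A_{j+1}=A_j\cup\bigcup_pB_c(K_p\cup Z_p),
\]
and let $c_{j+1}=\min(c,c_j/2)$ and $L_{j+1}=L_j+L'+1$. On $A_j\setminus Z_{j+1}^\circ$ the gradient of $H_{j+1}$ has norm at least $c_j-\tau$. On the rest of $A_{j+1}\setminus Z_{j+1}^\circ$ it has norm at least $c$. The other conditions follow directly from Proposition \ref{prop-local}.

At the last stage $A_J=M$. The function $f=\tilde H_J$, the balls of $Z_J$ and the constant $c(n)=c_J$ have the required properties. \qed

\appendix
\section{Strictly concave functions}\label{sec-app}

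We prove Lemma \ref{lem-cap}. The construction follows \cite{P93}, \cite{K02} and \cite[Section 7.1]{Pet07}, with an integral in place of a sum over a net. If $X$ is a point, a positive constant will do. So assume that $k=\dim X\ge1$.

Let $A\subset X\setminus\{x\}$ be a small closed ball, and let $\nu$ be the normalized $k$-dimensional Hausdorff measure on $A$. Let $z$ be near $x$, and let $\xi\in\Sigma_z$. Consider the set of $q\in A$ for which some geodesic from $z$ to $q$ makes an angle with $\xi$ in $[\pi/2-\vartheta,\pi/2+\vartheta]$. This set has measure at most $C\vartheta$, with $C$ independent of $z$ and $\xi$. Indeed, the logarithm at $z$ is a noncontracting map to the hyperbolic cone over $\Sigma_z$. For $k\ge2$, there is a noncontracting map $\Sigma_z\to S^{k-1}$ that preserves the distance from $\xi$; see \cite{BGP92}. For $k=1$ the set is empty when $\vartheta<\pi/2$.

Write $t_q(z)=|qz|-|qx|$. By the first variation formula and the estimate above, there is $c_1>0$ such that
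\begin{equation}\label{eq-L2}
\int_A\bigl((t_q\circ\gamma)'\bigr)^2\,d\nu(q)\ge c_1
\end{equation}
along every unit speed geodesic $\gamma$ near $x$, where we use right derivatives.

Choose a finite set $Q\subset X\setminus\{x\}$ such that the directions of chosen geodesics from $x$ to $Q$ are $\pi/4$-dense in $\Sigma_x$. Hinge comparison gives $\min_{q\in Q}t_q(z)\le-|xz|/2$ for $z$ near $x$. For a constant $B>0$ let $\phi(t)=\tau t/10-Bt^2$, and on $B_{4r}(x)$ set
\[
\varphi=\frac{\tau r}{20}+\int_A\phi(t_q)\,d\nu(q)+\frac\tau2\min_{q\in Q}t_q.
\]
We take $r$ so small that the preceding estimates hold on this ball and that $80Br\le\tau$. Then $0\le\phi'\le\tau/5$ on $[-4r,4r]$, so $\varphi$ is $(7\tau/10)$-Lipschitz.

Near $x$, the functions $t_q$ with $q\in A\cup Q$ are $C$-concave for a fixed $C$. By \eqref{eq-L2}, along every unit speed geodesic $\gamma$ in the ball,
\[
(\varphi\circ\gamma)''\le C\tau-2Bc_1
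\]
in the sense of distributions. This is at most $-\lambda$ if $B$ is chosen large enough. Moreover,
\[
\varphi(z)\le\frac{\tau r}{20}+\frac\tau{10}|xz|-\frac\tau4|xz|.
\]
Thus $\varphi(x)>0$, and $\varphi(z)\le-\tau r/40$ when $|xz|\ge r/2$.

To obtain a lift, approximate $\nu$ weakly by finitely supported probability measures. Transfer their atoms and the points of $Q$ to $M_i$, and use the same formula with $x_i$ in place of $x$. Since $\phi$ is concave and nondecreasing on the relevant interval, the resulting functions are $(7\tau/10)$-Lipschitz and uniformly semiconcave. Smoothing them on $B_{3r}(x_i)$ gives $\varphi_i$. \qed

\begin{thebibliography}{HHWZ26}

\bibitem[A08]{A08} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008), 269--284.

\bibitem[An92]{An92} M. T. Anderson, \emph{Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem}, Duke Math. J. 68 (1992), 67--82.

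\bibitem[BGP92]{BGP92} Yu. Burago, M. Gromov and G. Perelman, \emph{A. D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys 47 (1992), no. 2, 1--58.

\bibitem[CG90]{CG90} J. Cheeger and M. Gromov, \emph{Collapsing Riemannian manifolds while keeping their curvature bounded. II}, J. Differential Geom. 32 (1990), 269--298.

\bibitem[CR71]{CR71} P. E. Conner and F. Raymond, \emph{Injective operations of the toral groups}, Topology 10 (1971), 283--296.

\bibitem[EN85]{EN85} D. Eisenbud and W. Neumann, \emph{Three-dimensional link theory and invariants of plane curve singularities}, Ann. of Math. Stud. 110, Princeton Univ. Press, 1985.

\bibitem[F20]{F20} T. Fujioka, \emph{Application of good coverings to collapsing Alexandrov spaces}, arXiv:2010.02520.

\bibitem[FY92]{FY92} K. Fukaya and T. Yamaguchi, \emph{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. 136 (1992), 253--333.

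\bibitem[FY94]{FY94} K. Fukaya and T. Yamaguchi, \emph{Isometry groups of singular spaces}, Math. Z. 216 (1994), 31--44.

\bibitem[GR97]{GR97} V. Gershkovich and H. Rubinstein, \emph{Morse theory for Min-type functions}, Asian J. Math. 1 (1997), 696--715.

\bibitem[GW79]{GW79} R. E. Greene and H. Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979), 47--84.

\bibitem[G81]{G81} M. Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. 56 (1981), 179--195.

\bibitem[HHWZ26]{HHWZ26} H. Huang, X.-T. Huang, J. Wang and X. Zhu, \emph{Fibrations, the first Betti number, and almost nonnegative Ricci curvature}, arXiv:2605.24380.

\bibitem[HW20]{HW20} S. Huang and B. Wang, \emph{Rigidity of the first Betti number via Ricci flow smoothing}, arXiv:2004.09762.

\bibitem[K02]{K02} V. Kapovitch, \emph{Regularity of limits of noncollapsing sequences of manifolds}, Geom. Funct. Anal. 12 (2002), 121--137.

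\bibitem[KPT10]{KPT10} V. Kapovitch, A. Petrunin and W. Tuschmann, \emph{Nilpotency, almost nonnegative curvature, and the gradient flow on Alexandrov spaces}, Ann. of Math. 171 (2010), 343--373.

\bibitem[KW11]{KW11} V. Kapovitch and B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem[MY19]{MY19} A. Mitsuishi and T. Yamaguchi, \emph{Good coverings of Alexandrov spaces}, Trans. Amer. Math. Soc. 372 (2019), 8107--8130.

\bibitem[P93]{P93} G. Perelman, \emph{Elements of Morse theory on Aleksandrov spaces}, Algebra i Analiz 5 (1993), no. 1, 232--241.

\bibitem[Pet07]{Pet07} A. Petrunin, \emph{Semiconcave functions in Alexandrov's geometry}, Surveys in Differential Geometry XI, Int. Press, 2007, 137--201.

\bibitem[T70]{T70} D. Tischler, \emph{On fibering certain foliated manifolds over $S^1$}, Topology 9 (1970), 153--154.

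\bibitem[W26]{W26} J. Wang, \emph{Fibrations and nilpotent collapsing structure}, arXiv:2611.23726.

\bibitem[Y91]{Y91} T. Yamaguchi, \emph{Collapsing and pinching under a lower curvature bound}, Ann. of Math. 133 (1991), 317--357.

\bibitem[Y12]{Y12} T. Yamaguchi, \emph{Collapsing and essential coverings}, arXiv:1205.0441.

\bibitem[Z22]{Z22} S. Zamora, \emph{First Betti number and collapse}, arXiv:2209.12628.

\end{thebibliography}

\end{document}
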